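\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\HS}{\mathrm{HS}}

\title[The MAP without the OAP]{The Metric Approximation Property without the Operator Approximation Property for $C_r^*(\Gamma)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A Banach space has the \emph{metric approximation property} if its identity map is a pointwise limit of finite-rank contractions. We construct a finitely generated group $\Gamma$ such that $C_r^*(\Gamma)$ has this property and fails the operator approximation property. The same holds for its noncommutative $L^p$--spaces, for all finite $p\neq2$.
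\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a countable group. Haagerup \cite{Haa79} discovered that the reduced $C^*$--algebra of a free group has Grothendieck's metric approximation property (MAP). His finite-rank contractions are Fourier multipliers, so they sum the Fourier series of every element in norm. It soon emerged that they can be chosen completely contractive \cite{dCH85}. This led to weak amenability and to the \emph{approximation property} (AP) of Haagerup and Kraus, both defined by completely bounded multipliers (see, for example, \cite{CH89,HK94,JR03,Oza08,Miz08,GH10}). The group $\Gamma$ has the AP exactly when $C_r^*(\Gamma)$ has the \emph{operator approximation property} (OAP) \cite[Theorem~2.1]{HK94}.

The original question, in which only the Banach space norm is used, is less well understood. Obstructions are normally obtained by turning an approximating map into a Schur multiplier, and this requires complete boundedness. For instance, Haagerup \cite{Haa16} showed that the Fourier algebra of a higher-rank simple Lie group with finite center has no approximate identity bounded in multiplier norm, but for lattices he obtained only the completely bounded statement. Lafforgue and de la Salle \cite{LdlS11} proved that $C_r^*(\SL_3(\Z))$ fails the OAP, and this is presented in \cite{dlS22,dlS26} as the operator space counterpart of an expected failure of Grothendieck's property.

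The OAP implies Grothendieck's approximation property. Does the converse hold for $C^*$--algebras, or at least for reduced group $C^*$--algebras? In the same vein, must a discrete group be weakly amenable if its Fourier algebra has an approximate identity bounded in multiplier norm? To our knowledge both questions have been open. For general operator spaces, Arias \cite{Ari02} gave a Hilbertian counterexample to the first. For groups, the closest result is the criterion of Jolissaint--Valette \cite{JV91} and Brodzki--Niblo \cite{BN06}, which derives the MAP from rapid decay with respect to a proper, conditionally negative definite length function. It is not known to apply to any group without the AP. We answer both questions in the negative.

\begin{theorem}\label{thm:main}
There is a finitely generated group $\Gamma$ such that $C_r^*(\Gamma)$ has the MAP and does not have the OAP. Moreover, the following hold.
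\begin{enumerate}
\item The Fourier algebra $A(\Gamma)$ has an approximate identity of finitely supported functions of multiplier norm at most $1$. The group $\Gamma$ does not have the AP, and so is not weakly amenable.
\item For $1\leq p<\infty$ with $p\neq2$, the space $L^p(L(\Gamma))$ has the MAP and does not have the OAP.
\item $\Gamma$ has the invariant translation approximation property.
\end{enumerate}
\end{theorem}

The property in (3) is due to Roe \cite{Roe03}. Zacharias \cite{Zac06} proved that the AP implies it, and Theorem~\ref{thm:main} shows that the implication cannot be reversed. The positive assertions hold for every group that acts freely on the vertices of a finite-dimensional CAT(0) cube complex (Theorem~\ref{thm:cubical}).

We therefore have to sum Fourier series in norm over a group without the AP. Amrutam met this difficulty in his proof of the $C^*$--ISR property for $\PSL_n(\Z)$. His key observation \cite[Lemma~2.2]{Amr26} is that when the coefficients of two elements are matched one to one, the resulting series converges absolutely by Cauchy--Schwarz, although neither Fourier series need converge in norm. We apply this observation to an element and a functional. Section~\ref{sec:strategy} explains how it produces finite-rank contractions.

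\section{General strategy}\label{sec:strategy}
The argument of \cite{Haa79,JV91,BN06} starts from the positive definite functions $e^{-t\ell}$, where $\ell$ is a length function, and truncates them to large balls. Rapid decay makes the error small in multiplier norm, and properness of $\ell$ makes the truncation finitely supported.

Our length function will come from an action on a finite-dimensional CAT(0) cube complex. If it were proper, the group would be weakly amenable \cite{Miz08,GH10}, so we must allow infinite balls. Then $e^{-t\ell}$ does not tend to zero at infinity, and no finitely supported function is close to it in multiplier norm. The following proposition replaces truncation by a duality argument.

We use the notation of \S\ref{ssec:notation}. In particular, $\|\theta\|_{(n)}$ is the norm of the multiplier $M_\theta$ on $M_n(L(\Gamma))$.

\begin{proposition}\label{prop:strategy}
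Let $\varphi:\Gamma\to\CC$ satisfy the following conditions.
\begin{enumerate}
\item[(A)] $\varphi$ is positive definite and $\varphi(e)=1$.
\item[(B)] There is $K<\infty$ such that $\|\lambda(\varphi f)\|\leq K\|f\|_2$ for every finitely supported $f:\Gamma\to\CC$.
\end{enumerate}
Then, for each $n\geq1$, the function $\varphi$ is a pointwise limit of finitely supported functions $\theta$ with $\|\theta\|_{(n)}\leq1$.
\end{proposition}

The proof interchanges a sum and an integral. This is justified by the absolute convergence of a matched series, which we establish first. For $x\in M_n(L(\Gamma))$ and $\psi\in M_n(C_r^*(\Gamma))^*$, put
\[
 w_{x,\psi}(g)=\psi\bigl(\hat x(g)\otimes\lambda(g)\bigr).
\]

\begin{lemma}\label{lem:matching}
Assume (A) and (B), and let $\|x\|\leq1$ and $\|\psi\|\leq1$.
\begin{enumerate}
\item[(a)] The series $\sum_g\varphi(g)\,\hat x(g)\otimes\lambda(g)$ converges unconditionally in norm to $M_\varphi x$. In particular, $M_\varphi x\in M_n(C_r^*(\Gamma))$.
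\item[(b)] One has
\[
 \sum_g|\varphi(g)w_{x,\psi}(g)|\leq n^2K
 \qquad\text{and}\qquad
 \Bigl|\sum_g\varphi(g)w_{x,\psi}(g)\Bigr|\leq1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_{ij}$ be the entries of $x$. Then $\|\hat x_{ij}\|_2\leq1$. For a finite set $F\subseteq\Gamma$, condition (B) gives
\[
 \Bigl\|\sum_{g\in F}\varphi(g)\hat x_{ij}(g)\lambda(g)\Bigr\|
 \leq K\Bigl(\sum_{g\in F}|\hat x_{ij}(g)|^2\Bigr)^{1/2}.
\]
Hence the series in (a) converges unconditionally. Its sum has the same Fourier coefficients as $M_\varphi x$, which proves (a).

Put $\psi_{ij}(g)=\psi(e_{ij}\otimes\lambda(g))$. By (B), we have
\[
 \Bigl|\sum_gf(g)\varphi(g)\psi_{ij}(g)\Bigr|\leq K\|f\|_2
\]
for all finitely supported $f$. Thus $\|\varphi\psi_{ij}\|_2\leq K$. Since $w_{x,\psi}=\sum_{i,j}\hat x_{ij}\psi_{ij}$, Cauchy--Schwarz gives
\[
 \sum_g|\varphi(g)w_{x,\psi}(g)|
 \leq\sum_{i,j}\|\hat x_{ij}\|_2\,\|\varphi\psi_{ij}\|_2\leq n^2K .
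\]
Finally, (a) shows that $\sum_g\varphi(g)w_{x,\psi}(g)=\psi(M_\varphi x)$. By (A) the map $M_\varphi$ is completely contractive, so this number has modulus at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strategy}]
Give $\CC^\Gamma$ the product topology. Its dual is the space $\CC[\Gamma]$ of finitely supported functions, under the pairing $\langle f,h\rangle=\sum_gf(g)h(g)$. Let
\[
 \Omega=\{w_{x,\psi}:\|x\|\leq1,\ \|\psi\|\leq1\}\subseteq\CC^\Gamma .
\]
For fixed $g$, the number $w_{x,\psi}(g)=\sum_{i,j}\hat x_{ij}(g)\psi_{ij}(g)$ is jointly weak-* continuous in $(x,\psi)$. Both unit balls are weak-* compact, so $\Omega$ is compact. It is also metrizable and balanced. For $\theta\in\CC[\Gamma]$ we have $\langle w_{x,\psi},\theta\rangle=\psi(M_\theta x)$. Therefore the polar of $\Omega$ is
\[
 \mathcal B=\{\theta\in\CC[\Gamma]:\|\theta\|_{(n)}\leq1\}.
\]

Suppose that $\varphi$ is not in the closure of $\mathcal B$ in $\CC^\Gamma$. As $\mathcal B$ is absolutely convex, there is $f\in\CC[\Gamma]$ such that
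\begin{equation}\label{eq:separate}
 |\langle f,\theta\rangle|\leq1<|\langle f,\varphi\rangle|
 \qquad(\theta\in\mathcal B).
\end{equation}
By the bipolar theorem, $f$ lies in the closed convex hull of $\Omega$. The barycenters of Borel probability measures on $\Omega$ form a compact convex set containing $\Omega$. So there is such a measure $\rho$ with $f(g)=\int_\Omega w(g)\,d\rho(w)$ for every $g\in\Gamma$.

The first estimate in Lemma~\ref{lem:matching}(b) allows us to apply Fubini's theorem, and the second then gives
\[
 |\langle f,\varphi\rangle|
 =\Bigl|\int_\Omega\sum_g\varphi(g)w(g)\,d\rho(w)\Bigr|\leq1 .
\]
This contradicts \eqref{eq:separate}.
\end{proof}

The bound $n^2K$ is needed only to justify the interchange, so it does not appear in the conclusion. It does depend on $n$, and the proposition gives no control of completely bounded norms.

We now need a group which has many functions satisfying (A) and (B), and on which completely bounded maps are rigid. Its generators will be arranged in finite levels. Each level carries two disjoint bipartite graphs whose normalized adjacency matrices are very close. The relations identify the edges of one of these graphs with the edges of a graph on the next level. A completely bounded multiplier then has nearly the same average on consecutive levels, with summable errors. On the other hand, all the relations are squares, and the presentation complex is nonpositively curved. This supplies (A) and (B).

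\section{Notation and Preliminaries}\label{sec:prelim}
\subsection{Notation}\label{ssec:notation}
All groups are countable. We denote the left regular representation by $\lambda$ and the canonical trace on $L(\Gamma)$ by $\tau_0$. For finitely supported $f$, put $\lambda(f)=\sum_gf(g)\lambda(g)$. The Fourier coefficients of $x$ are $\hat x(g)=\tau_0(x\lambda(g)^*)$; for a matrix over $L(\Gamma)$ they are taken entrywise. The Fourier algebra $A(\Gamma)$ is the predual of $L(\Gamma)$.

If $\theta$ is finitely supported, we set
\[
 M_\theta x=\sum_g\theta(g)\,\hat x(g)\otimes\lambda(g)
 \qquad\bigl(x\in M_n(L(\Gamma))\bigr),
\]
and write $\|\theta\|_{(n)}$ for the norm of this map. These norms increase with $n$, and $\|\theta\|_{(1)}$ is the multiplier norm of $\theta$ on $A(\Gamma)$.

If $\varphi$ is positive definite with $\varphi(e)=1$, Schur multiplication by the kernel $(g,h)\mapsto\varphi(gh^{-1})$ is a normal unital completely positive map on $B(\ell^2\Gamma)$. We denote it, and its matrix amplifications, by $M_\varphi$. It preserves $L(\Gamma)$, where it multiplies Fourier coefficients by $\varphi$.

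The uniform Roe algebra $C_u^*(\Gamma)$ is the norm-closed span of the operators $f\lambda(g)$ with $f\in\ell^\infty(\Gamma)$ and $g\in\Gamma$. The \emph{invariant translation approximation property} is the equality $C_u^*(\Gamma)\cap L(\Gamma)=C_r^*(\Gamma)$.

\subsection{The operator approximation property}\label{ssec:oap}
An operator space $X$ has the OAP if there is a net of finite-rank maps $\Phi_i:X\to X$ such that $\id\otimes\Phi_i$ converges pointwise to the identity on $\mathcal K(\ell^2)\otimes_{\min}X$. Let $\widehat\otimes$ denote the operator space projective tensor product. We use two standard facts \cite[\S7.1 and \S11.2]{ER00}. First, $(W\widehat\otimes X)^*=CB(X,W^*)$ isometrically. Second, if either $W$ or $X$ has the OAP, then the canonical map
\begin{equation}\label{eq:canonical}
 W\widehat\otimes X\longrightarrow W\otimes_{\min}X
\end{equation}
is injective.

For $2<p<\infty$, put $X_p(\Gamma)=Y_p(\Gamma)=L^p(L(\Gamma))$, with its usual operator space structure \cite{Pis98}. Put $X_\infty(\Gamma)=C_r^*(\Gamma)$ and $Y_\infty(\Gamma)=L(\Gamma)$. If $\Phi:X_p(\Gamma)\to Y_p(\Gamma)$ is completely bounded, then $\id_{M_k}\otimes\Phi$ has norm at most $\|\Phi\|_{\cb}$ for the $L^p$--norm of $(M_k\otimes L(\Gamma),\mathrm{Tr}\otimes\tau_0)$; see \cite[Chapters~1 and~3]{Pis98}. We associate with $\Phi$ the function
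\[
 \varphi_\Phi(g)=\tau_0\bigl(\Phi(\lambda(g))\lambda(g)^*\bigr).
\]
The next lemma is the usual passage from completely bounded maps to Schur multipliers (compare \cite{Haa16,LdlS11}), in the form that we need.

\begin{lemma}\label{lem:schur}
Let $2<p\leq\infty$, let $a_1,\ldots,a_k,b_1,\ldots,b_k\in\Gamma$, and let $m\in M_k$. For every completely bounded $\Phi:X_p(\Gamma)\to Y_p(\Gamma)$,
\[
 \Bigl|\sum_{i,j}m_{ij}\,\varphi_\Phi(a_i^{-1}b_j)\Bigr|
 \leq k^{1+1/p}\,\|m\|\,\|\Phi\|_{\cb}.
\]
\end{lemma}

\begin{proof}
Consider the unitaries $U=\sum_ie_{ii}\otimes\lambda(a_i)$ and $V=\sum_je_{jj}\otimes\lambda(b_j)$. The element
\[
 y=U^*(m\otimes1)V=[m_{ij}\lambda(a_i^{-1}b_j)]_{i,j}
\]
has $L^p$--norm $\|m\|_p\leq k^{1/p}\|m\|$. By the trace property,
\[
 (\id\otimes\tau_0)\bigl(U\,(\id\otimes\Phi)(y)\,V^*\bigr)
 =[m_{ij}\varphi_\Phi(a_i^{-1}b_j)]_{i,j}.
\]
The conditional expectation $\id\otimes\tau_0$ is contractive on $L^p$. So the matrix on the right has Schatten $p$--norm, and hence operator norm, at most $k^{1/p}\|m\|\|\Phi\|_{\cb}$. The sum of the entries of a $k\times k$ matrix has modulus at most $k$ times its operator norm.
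\end{proof}

\subsection{Cube complexes}\label{ssec:cubes}
Let $\mathcal X$ be a CAT(0) cube complex of finite dimension $D$, not assumed locally finite. Let $V$ be its vertex set, with the edge-path metric $d$. Write $[y,z]$ for the set of vertices on geodesics from $y$ to $z$. We use the following facts from \cite{Sag95,Che00}.

The $1$--skeleton of $\mathcal X$ is a simple graph in which every $4$--cycle bounds a square. The distance between two vertices is the number of hyperplanes separating them, and at most $D$ hyperplanes can cross pairwise. Any three vertices $y,z,w$ have a unique \emph{median}, which is the only point of $[y,z]\cap[z,w]\cap[w,y]$.

\begin{lemma}\label{lem:interval}
For $y,z\in V$ and an integer $R\geq0$, at most $(R+1)^D$ vertices $v\in[y,z]$ satisfy $d(y,v)\leq R$.
\end{lemma}

\begin{proof}
Order the hyperplanes separating $y$ from $z$ by inclusion of their halfspaces containing $y$. Incomparable hyperplanes cross, so by Dilworth's theorem this set is a union of $D$ chains. A vertex $v\in[y,z]$ is determined by the hyperplanes separating it from $y$. These all separate $y$ from $z$, and they form an initial segment of each chain. If $d(y,v)\leq R$, there are at most $R+1$ possibilities for each segment.
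\end{proof}

Suppose now that $\Gamma$ acts on $\mathcal X$ by cubical automorphisms, and that the action on $V$ is free. Fix $o\in V$ and put $\ell(g)=d(o,go)$. The following estimate is proved by the median argument of Chatterji--Ruane \cite{CR05} and Sapir \cite{Sap15}. We give the proof because here the balls of $\ell$ and the set of vertex orbits may both be infinite.

\begin{lemma}\label{lem:haagerup}
If $f$ is finitely supported and $\ell\leq R$ on its support, then $\|\lambda(f)\|\leq(R+1)^{3D/2}\|f\|_2$.
\end{lemma}

\begin{proof}
We may assume that $f\geq0$. It suffices to bound
\[
 \Sigma=\sum_{ghk=e}f(g)\xi(h)\eta(k)
\]
by $(R+1)^{3D/2}\|f\|_2\|\xi\|_2\|\eta\|_2$, for finitely supported $\xi,\eta\geq0$.

Triples $(g,h,k)$ with $ghk=e$ correspond to left translation classes of triples $(a,b,c)\in\Gamma^3$, through $(g,h,k)=(a^{-1}b,b^{-1}c,c^{-1}a)$. Let $V_0$ be a set of representatives of the orbits in $V$. By freeness, each class contains exactly one triple for which the median of $ao,bo,co$ lies in $V_0$. For $v\in V_0$, define three matrices indexed by $\Gamma$:
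\[
\begin{aligned}
 F_v(a,b)&=f(a^{-1}b)&&\text{if }v\in[ao,bo],\\
 \Xi_v(b,c)&=\xi(b^{-1}c)&&\text{if }v\in[bo,co]\text{ and }d(bo,v)\leq R,\\
 H_v(c,a)&=\eta(c^{-1}a)&&\text{if }v\in[co,ao]\text{ and }d(ao,v)\leq R.
\end{aligned}
\]
All other entries are zero. If $f(a^{-1}b)\neq0$, then the median lies within distance $R$ of both $ao$ and $bo$. Hence
\[
 \Sigma\leq\sum_{v\in V_0}\sum_{a,b,c}F_v(a,b)\Xi_v(b,c)H_v(c,a)
 \leq\sum_{v\in V_0}\|F_v\|_{\HS}\|\Xi_v\|_{\HS}\|H_v\|_{\HS}.
\]

By freeness again, the map $(v,a,b)\mapsto(a^{-1}v,a^{-1}b)$ is injective on $V_0\times\Gamma^2$. Lemma~\ref{lem:interval} therefore gives
\[
 \sum_{v\in V_0}\|F_v\|_{\HS}^2\leq\sum_gf(g)^2\,\bigl|[o,go]\bigr|\leq(R+1)^D\|f\|_2^2 .
\]
Translating by $b^{-1}$ and by $a^{-1}$, respectively, we obtain in the same way
\[
 \sum_{v\in V_0}\|\Xi_v\|_{\HS}^2\leq(R+1)^D\|\xi\|_2^2,
 \qquad
 \sum_{v\in V_0}\|H_v\|_{\HS}^2\leq(R+1)^D\|\eta\|_2^2 .
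\]
For nonnegative sequences, $\sum_v\alpha_v\beta_v\gamma_v\leq\|\alpha\|_2\|\beta\|_2\|\gamma\|_2$. The required bound follows.
\end{proof}

\begin{lemma}\label{lem:poisson}
For every $t>0$, the function $\varphi_t=e^{-t\ell}$ satisfies (A) and (B).
\end{lemma}

\begin{proof}
Let $\chi_y$ be the indicator function of the set of hyperplanes separating $y$ from $o$. Then $d(y,z)=\|\chi_y-\chi_z\|_2^2$, as in \cite{NR97}. By Schoenberg's theorem, $\varphi_t$ is positive definite. To prove (B), decompose $f$ according to the value of $\ell$ and apply Lemma~\ref{lem:haagerup} to each part. This gives (B) with $K=\sum_{R\geq0}e^{-tR}(R+1)^{3D/2}$.
\end{proof}

\subsection{Two nearby bipartite graphs}\label{ssec:graphs}
We next choose the combinatorial data for the presentation. Let $J_q$ be the $q\times q$ matrix with all entries equal to $1$.

\begin{lemma}\label{lem:random}
Let $I$ be a set with $k\geq1$ elements, let $S\subseteq I\times I$, and let $q\geq1$. There is a map $\kappa:S\to\{1,\ldots,q\}^2$ such that
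\[
 Z=\sum_{(i,j)\in S}e_{ji}\otimes\bigl(e_{\kappa(i,j)}-q^{-2}J_q\bigr)
\]
has operator norm at most $8\sqrt{kq}$.
\end{lemma}

\begin{proof}
Choose the values of $\kappa$ independently and uniformly. Fix unit vectors $\xi=(\xi_i)$ and $\eta=(\eta_j)$ in $\R^I\otimes\R^q$. Then
\[
 \langle Z\xi,\eta\rangle=\sum_{(i,j)\in S}(N_{ij}-\mathbb EN_{ij}),
 \qquad N_{ij}=\langle e_{\kappa(i,j)}\xi_i,\eta_j\rangle .
\]
The variables $N_{ij}$ are independent and satisfy $|N_{ij}|\leq\|\xi_i\|\|\eta_j\|$. The squares of these bounds sum to at most $1$. By Hoeffding's inequality,
\[
 \mathbb P\bigl(|\langle Z\xi,\eta\rangle|>4\sqrt{kq}\bigr)\leq2e^{-8kq}.
\]
The unit sphere of $\R^{kq}$ has a $\frac14$--net with at most $9^{kq}$ points. The norm of $Z$ is at most twice the maximum of $|\langle Z\xi,\eta\rangle|$ over pairs from this net. Since $2\cdot81^{kq}e^{-8kq}<1$, some choice of $\kappa$ has the required property.
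\end{proof}

Let $I_1$ be a one-point set, and put $I_{n+1}=I_n\times\{1,\ldots,n+1\}$. Thus $|I_n|=n!$. We define sets $S_n\subseteq I_n\times I_n$ recursively, starting from $S_1=I_1\times I_1$.

Given $S_n$, apply Lemma~\ref{lem:random} with $q=n+1$ to obtain a map $\kappa_n$. For $s=(i,j)\in S_n$ with $\kappa_n(s)=(u,v)$, put
\begin{equation}\label{eq:prime}
 s'=\bigl((j,u),(i,v)\bigr)\in I_{n+1}\times I_{n+1}.
\end{equation}
The map $s\mapsto s'$ is injective. Denote its image by $T_{n+1}$, and set
\[
 S_{n+1}=\bigl\{\bigl((j,u),(i,v)\bigr):(i,j)\in S_n,\ 1\leq u,v\leq n+1\bigr\}\setminus T_{n+1}.
\]
Then $|T_{n+1}|=|S_n|$ and $|S_{n+1}|=((n+1)^2-1)|S_n|$. By induction,
\begin{equation}\label{eq:size}
 |S_n|=\frac{n+1}{2n}(n!)^2\geq\frac{(n!)^2}{2}.
\end{equation}
We view the indicator function of a subset of $I_n\times I_n$ as a matrix.

\begin{lemma}\label{lem:close}
For $n\geq2$, the matrix $m_n=|T_n|^{-1}1_{T_n}-|S_n|^{-1}1_{S_n}$ satisfies $\|m_n\|\leq16n^2(n!)^{-3/2}$.
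\end{lemma}

\begin{proof}
The matrix $Z$ associated with $\kappa_{n-1}$ is $1_{T_n}-n^{-2}(1_{T_n}+1_{S_n})$. Since $|S_n|=(n^2-1)|T_n|$, we have $m_n=n^2|S_n|^{-1}Z$. Now use $\|Z\|\leq8\sqrt{n!}$ and \eqref{eq:size}.
\end{proof}

\subsection{The square complex}\label{ssec:group}
Take generators $a_i$ and $b_i$ indexed by the disjoint union of the sets $I_n$. We say that they have \emph{level} $n$ when $i\in I_n$. For $s=(i,j)\in I_n\times I_n$, put $g_s=a_i^{-1}b_j$. Define
\[
 G=\bigl\langle\,a_i,b_i\ \big|\ g_s=g_{s'}\ \text{ for all }n\geq1\text{ and }s\in S_n\,\bigr\rangle .
\]

\begin{lemma}\label{lem:cat0}
The group $G$ acts freely on a CAT(0) square complex. For each $n$, the elements $g_s$ with $s\in S_n$ are pairwise distinct.
\end{lemma}

\begin{proof}
The presentation complex has one vertex, and all its $2$--cells are squares. By Gromov's link condition \cite[Chapter~II.5]{BH99}, its universal cover is CAT(0) provided that the link of the vertex is a simple graph without triangles.

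Each generator $c$ gives two vertices of the link, its initial end $c^-$ and its terminal end $c^+$. Let $s=(i,j)\in S_n$ and $s'=(i',j')$. The four corners of the relator $a_i^{-1}b_jb_{j'}^{-1}a_{i'}$ give the edges
\[
 \{a_i^-,b_j^-\},\qquad\{a_{i'}^-,b_{j'}^-\},\qquad
 \{a_i^+,a_{i'}^+\},\qquad\{b_j^+,b_{j'}^+\}.
\]
No edge joins an initial end to a terminal end, so we treat the two kinds separately.

On the initial ends, every edge joins a letter $a$ to a letter $b$, so the graph is bipartite. Its edges in level $n$ are indexed by the pairs in $S_n$ and, if $n\geq2$, in $T_n$. These two sets are disjoint and $s\mapsto s'$ is injective. Hence no edge is repeated.

On the terminal ends, every edge joins consecutive levels, so the graph is again bipartite. By \eqref{eq:prime}, the index $i'$ determines $j$, and $j'$ determines $i$. Thus each of the pairs $(i,i')$ and $(j,j')$ determines $s$, and no edge is repeated. The link condition holds, and $G$ acts freely on the universal cover.

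The $1$--skeleton of this cover is the Cayley graph of $G$. It is simple, so the generators are distinct in $G$. Suppose that $a_i^{-1}b_j=a_k^{-1}b_l$ for distinct pairs $(i,j),(k,l)\in S_n$. Then $i\neq k$ and $j\neq l$. The cyclically reduced word $a_i^{-1}b_jb_l^{-1}a_k$ therefore labels a $4$--cycle, which must bound a square. All four letters have level $n$, whereas every square involves two levels. This is a contradiction.
\end{proof}

Let $\mu_n$ be the uniform probability measure on $\{g_s:s\in S_n\}$. By Lemma~\ref{lem:cat0} and \eqref{eq:size},
\begin{equation}\label{eq:spread}
 \|\mu_n\|_2=|S_n|^{-1/2}\longrightarrow0 .
\end{equation}

\begin{proposition}\label{prop:rigid}
Let $2<p\leq\infty$, and let $\Phi:X_p(G)\to Y_p(G)$ be completely bounded. For every $n\geq2$,
\[
 |\langle\mu_{n-1}-\mu_n,\varphi_\Phi\rangle|\leq\varepsilon_n(p)\|\Phi\|_{\cb},
 \qquad\text{where }\varepsilon_n(p)=16n^2(n!)^{1/p-1/2}.
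\]
Moreover, $\sum_n\varepsilon_n(p)<\infty$.
\end{proposition}

\begin{proof}
The relations of $G$ say that $\mu_{n-1}$ is the average of $\delta_{g_s}$ over $s\in T_n$. Hence
\[
 \mu_{n-1}-\mu_n=\sum_{i,j\in I_n}m_n(i,j)\,\delta_{a_i^{-1}b_j}.
\]
Apply Lemma~\ref{lem:schur} with $k=n!$, and then Lemma~\ref{lem:close}. The series converges because $1/p<1/2$.
\end{proof}

\section{Proof of the main result}\label{sec:main}
We first collect the positive consequences of a free cubical action. We then pass to a finitely generated subgroup of $G$ and use Proposition~\ref{prop:rigid} to find a nonzero element in the kernel of \eqref{eq:canonical}.

\begin{theorem}\label{thm:cubical}
Let $\Gamma$ act on a finite-dimensional CAT(0) cube complex, freely on the vertices. Then there are finitely supported functions $\theta_k$ such that $\theta_k\to1$ pointwise and $\|\theta_k\|_{(k)}\leq1$. Moreover:
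\begin{enumerate}
\item $(\theta_k)$ is an approximate identity of $A(\Gamma)$, and $M_{\theta_k}x\to x$ in norm for every $x\in C_r^*(\Gamma)$;
\item $C_r^*(\Gamma)$ and the spaces $L^p(L(\Gamma))$, $1\leq p<\infty$, have the MAP;
\item $\Gamma$ has the invariant translation approximation property.
\end{enumerate}
\end{theorem}

\begin{proof}
The functions $\varphi_t$ of Lemma~\ref{lem:poisson} tend to $1$ pointwise as $t\to0$. Enumerate $\Gamma$. Given $k$, choose $t$ such that $|\varphi_t-1|<1/k$ on the first $k$ elements. Proposition~\ref{prop:strategy} provides a finitely supported $\theta_k$ with $\|\theta_k\|_{(k)}\leq1$ and $|\theta_k-\varphi_t|<1/k$ on those elements. Then $\theta_k\to1$ pointwise.

In particular, $\|\theta_k\|_{(1)}\leq1$. Finite Fourier sums are dense in $C_r^*(\Gamma)$, and finitely supported functions are dense in $A(\Gamma)$. This proves (1) and the MAP for $C_r^*(\Gamma)$.

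Put $\check\theta_k(g)=\theta_k(g^{-1})$. The isometric anti-automorphism $\lambda(g)\mapsto\lambda(g^{-1})$ of $L(\Gamma)$ conjugates $M_{\theta_k}$ to $M_{\check\theta_k}$. Since $\tau_0(M_{\theta_k}(x)y)=\tau_0(xM_{\check\theta_k}(y))$, it follows that $M_{\theta_k}$ is contractive on $L^1(L(\Gamma))$. By interpolation it is contractive on every $L^p(L(\Gamma))$. Finite Fourier sums are dense when $p<\infty$, and (2) follows.

For (3), note that $M_{\varphi_t}(f\lambda(g))=\varphi_t(g)f\lambda(g)$ for $f\in\ell^\infty(\Gamma)$. The maps $M_{\varphi_t}$ are contractions, so $M_{\varphi_t}x\to x$ in norm as $t\to0$ for every $x\in C_u^*(\Gamma)$. If $x$ also belongs to $L(\Gamma)$, then $M_{\varphi_t}x\in C_r^*(\Gamma)$ by Lemma~\ref{lem:matching}(a). Hence $x\in C_r^*(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $N$ such that $\sum_{n>N}\varepsilon_n(\infty)\leq1/2$, and let $\Gamma\leq G$ be generated by the finite set $\{g_s:s\in S_N\}$. By Lemma~\ref{lem:cat0}, Theorem~\ref{thm:cubical} applies to $\Gamma$. This gives all the positive assertions. We prove the negative ones in three steps.

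\smallskip\noindent
\textit{Step-1:} $\mu_n(\Gamma)\geq1/2$ for every $n\geq N$.

Let $E$ be the canonical conditional expectation of $L(G)$ onto $L(\Gamma)$. It induces a complete contraction $X_p(G)\to X_p(\Gamma)$ for each $p$, and $\varphi_E=1_\Gamma$. Proposition~\ref{prop:rigid} gives $|\mu_{n-1}(\Gamma)-\mu_n(\Gamma)|\leq\varepsilon_n(\infty)$. Since $\mu_N(\Gamma)=1$, the claim follows from the choice of $N$.

\smallskip\noindent
\textit{Step-2:} The measures $\mu_n$ define a nonzero tensor.

Fix $2<p\leq\infty$. Put $X=X_p(\Gamma)$, and let $W$ be the operator space predual of $Y_p(\Gamma)$. Let $\omega_g\in W$ be the functional $y\mapsto\hat y(g)$, and set
\[
 u_n=\sum_{g\in\Gamma}\mu_n(g)\,\omega_g\otimes\lambda(g)\in W\widehat\otimes X .
\]
The dual of $W\widehat\otimes X$ is $CB(X,Y_p(\Gamma))$. For $\Phi$ in this space, regard $\Phi\circ E$ as a map from $X_p(G)$ to $Y_p(G)$. The function $\varphi_{\Phi\circ E}$ equals $\varphi_\Phi$ on $\Gamma$ and vanishes elsewhere. So $\langle u_n,\Phi\rangle=\langle\mu_n,\varphi_{\Phi\circ E}\rangle$, and Proposition~\ref{prop:rigid} yields
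\[
 \|u_{n-1}-u_n\|_{W\widehat\otimes X}\leq\varepsilon_n(p).
\]
Thus $(u_n)$ converges to some $u\in W\widehat\otimes X$. If $\iota:X\to Y_p(\Gamma)$ is the inclusion, then Step-1 gives
\[
 \langle u,\iota\rangle=\lim_n\mu_n(\Gamma)\geq1/2 .
\]
In particular, $u\neq0$.

\smallskip\noindent
\textit{Step-3:} The image of $u$ in $W\otimes_{\min}X$ is zero.

Let $y\in Y_p(\Gamma)=W^*$ and $\psi\in X^*$. Since $p\geq2$, we have $\hat y\in\ell^2(\Gamma)$. By Cauchy--Schwarz and \eqref{eq:spread},
\[
 |\langle u_n,y\otimes\psi\rangle|
 =\Bigl|\sum_{g\in\Gamma}\mu_n(g)\hat y(g)\psi(\lambda(g))\Bigr|
 \leq\|\mu_n\|_2\,\|\hat y\|_2\,\|\psi\|\longrightarrow0 .
\]
The functionals $y\otimes\psi$ separate the points of $W\otimes_{\min}X$, so the claim follows.

\smallskip
The map \eqref{eq:canonical} is therefore not injective, and neither $X$ nor $W$ has the OAP. The space $W$ is $L^{p'}(L(\Gamma))$ with the opposite operator space structure, where $1/p+1/p'=1$. Passing to the opposite does not affect the OAP. Letting $p$ range over $(2,\infty]$, we conclude that the OAP fails for $C_r^*(\Gamma)$ and for $L^r(L(\Gamma))$ whenever $1\leq r<\infty$ and $r\neq2$. By \cite[Theorem~2.1]{HK94}, $\Gamma$ does not have the AP. Weak amenability implies the AP \cite{HK94}, so $\Gamma$ is not weakly amenable.
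\end{proof}

\begin{remark}
The example can be taken simple, exact and monotracial. Adding a free generator to the presentation only adds two isolated vertices to the link. So $\Gamma*\Z$ also acts freely on a CAT(0) square complex, and $C_r^*(\Gamma*\Z)$ has the MAP. It fails the OAP because it has a conditional expectation onto $C_r^*(\Gamma)$. It is simple with a unique trace by \cite{PS79}. It is exact because a countable group acting on a finite-dimensional CAT(0) cube complex with exact vertex stabilizers is exact \cite{GN11}.
\end{remark}

\begin{remark}
For every nuclear $C^*$--algebra $B$, the algebra $C_r^*(\Gamma)\otimes_{\min}B$ has the MAP. Indeed, if $\alpha:B\to M_n$ and $\beta:M_n\to B$ are completely positive contractions and $k\geq n$, then $M_{\theta_k}\otimes\beta\alpha$ is a finite-rank contraction, and such maps approximate the identity pointwise. Thus even the MAP of the stabilization does not imply the OAP.
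\end{remark}

\section*{Acknowledgements}
The use of an absolutely convergent matched series in place of the AP is taken from \cite{Amr26}. The duality argument in Proposition~\ref{prop:strategy} is modelled on Grothendieck's proof that a reflexive space with the approximation property has the MAP \cite{Gro55}; see also \cite{LNO00}. The telescoping sequence of averages follows the scheme of Enflo \cite{Enf73} and Lafforgue--de la Salle \cite{LdlS11}, and random choices were introduced into that scheme by Davie \cite{Dav73}.

\end{document}
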